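# ON THE MEAN SQUARE OF GL(3) TWISTS OF HECKE SERIES AT CENTRAL POINTS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be any Hecke–Maass cusp form for $\mathrm{SL}(3,\mathbb Z)$, and let $H_j(s,F)$ be its Rankin–Selberg convolution with the $j$-th Maass wave form for the modular group. We establish the bound
$$\sum_{\kappa_j\le T}\alpha_j|H_j(\tfrac12,F)|^2\ll_{F,\varepsilon}T^{8/3+\varepsilon},$$
where the spectral large sieve gives the exponent $3$. The proof rests on the Fourier expansion of a Poincaré series along long horocycles and on a large sieve inequality for Kloosterman sums. We deduce a subconvexity bound and a result on simultaneous non-vanishing.

## 1. Introduction and statement of results

This paper deals with a mean value which lies beyond those considered by A. Ivić and M. Jutila [10]. Let $\psi_j$ run over an orthonormal basis of Hecke–Maass cusp forms for $\Gamma=\mathrm{PSL}(2,\mathbb Z)$, with Laplace eigenvalues $\lambda_j=\kappa_j^2+\frac14$, parity signs $\varepsilon_j$, Hecke eigenvalues $t_j(n)$ and weights $\alpha_j=|\rho_j(1)|^2/\cosh\pi\kappa_j$, as in [21]. The Hecke series $H_j(s)=\sum t_j(n)n^{-s}$ satisfies $H_j(s)=X_j(s)H_j(1-s)$, where
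$$X_j(s)=2^{2s-1}\pi^{2s-2}\Gamma(1-s+i\kappa_j)\Gamma(1-s-i\kappa_j)(\varepsilon_j\cosh\pi\kappa_j-\cos\pi s).$$
Ivić's conjectured asymptotic formula [10, (1.8)] for the sum of $\alpha_jH_j^k(\frac12)$ over $\kappa_j\le T$ is known for $k\le4$, and R. Khan [14] bounded the fifth moment.

The sixth moment is the first even moment for which the spectral large sieve is not sharp. It is the degenerate case of the following problem. Let $F$ be a Hecke–Maass cusp form for $\mathrm{SL}(3,\mathbb Z)$ with coefficients $A(m,n)$, $A(1,1)=1$. Its dual $\overline F$ has coefficients $\overline{A(m,n)}=A(n,m)$. The function
$$H_j(s,F)=\sum_{m,n\ge1}A(m,n)t_j(n)(m^2n)^{-s}\qquad(\Re s>1)$$
extends to an entire function, and (see [7], [12])
$$H_j(s,F)=X_j(s-\mu_1)X_j(s-\mu_2)X_j(s-\mu_3)H_j(1-s,\overline F),\tag{1.1}$$
where the $\mu_i$ depend only on $F$, $\sum\mu_i=0$ and $|\Re\mu_i|<\frac12$. If $F$ is replaced by the minimal Eisenstein series with trivial parameters, then $H_j(s,F)$ becomes $H_j^3(s)$. The large sieve yields
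$$\sum_{\kappa_j\le T}\alpha_j|H_j(\tfrac12,F)|^2\ll_{F,\varepsilon}T^{3+\varepsilon},\tag{1.2}$$
which for a single term is just the convexity bound. Our main result saves a power of $T$.

**THEOREM 1.** *For every Hecke–Maass cusp form $F$ for $\mathrm{SL}(3,\mathbb Z)$ we have*
$$\sum_{\kappa_j\le T}\alpha_j|H_j(\tfrac12,F)|^2\ll_{F,\varepsilon}T^{8/3+\varepsilon}.\tag{1.3}$$

Together with known results on Hecke series, this gives

**THEOREM 2.** *For large $T$, the number of $j$ with $\kappa_j\le T$ and $H_j(\frac12)H_j(\frac12,F)\ne0$ is $\gg_{F,\varepsilon}T^{4/5-\varepsilon}$.*

Since $\alpha_j\gg\kappa_j^{-\varepsilon}$, Theorem 1 also has the following

**Corollary.** *Whether or not $F$ is self-dual, $H_j(\frac12,F)\ll_{F,\varepsilon}\kappa_j^{4/3+\varepsilon}$.*

To our knowledge, the literature contains no improvement of (1.2). M.P. Young obtained bounds of Lindelöf strength after an additional integration over $|t|\le T^{1-\varepsilon}$ on the critical line [22], and at the special points $\frac12+i\kappa_j$ [23]. Both recover the convexity bound. The closest analogue of (1.3) is the bound $T^{4/3+\varepsilon}$ of A. Dasgupta, W.H. Leung and Young [5] for the mean square of $L(\frac12+it,F)$.

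For self-dual $F$ the central values are non-negative, so that first moments give individual bounds. This approach of X. Li [18] has led to the exponent $8/7$ (see [19], [5]), which is stronger than the Corollary in that case. For general $F$, S. Kumar [15] obtained the exponent $\frac32-\frac1{51}$. The recent preprint [24] gives a further individual bound, with which we make no comparison.

The exponent in (1.3) should be $2$, and we fall short of this. Nor do we improve on the sixth moment of $H_j(\frac12)$ itself, where the factorization of the $L$-function and Jutila's twelfth moment [13] already give $5/2$.

The proof realizes the central values as spectral coefficients of a Poincaré series, using the Kirillov model as in [3] and [1]. The Fourier coefficients of this series are transformed by Voronoi summation, reciprocity and Poisson summation. These steps are familiar from first moments ([4], [18], [19], [16]; see also [2]). The decisive estimate is Lemma 4. Its proof follows the scheme of [5] (Poisson summation, reciprocity, characters, large sieve), and we apply it after lengthening the sum, a device used by D.R. Heath-Brown [8].

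The lemmas are collected in Section 2. Theorems 1 and 2 are proved in Sections 3 and 4, and Section 5 comments on the exponent.

## 2. The necessary lemmas

Throughout, $T$ is large and $\eta>0$ is small and fixed. Implied constants may depend on $F$ and $\eta$. We write $X\preceq Y$ if $X\ll T^{c\eta}Y$ with an absolute constant $c$. A quantity is *negligible* if it is $O_B(T^{-B})$ for every $B$. A *weight* is a smooth function supported in a fixed compact subset of $(0,\infty)$, each of whose derivatives is bounded independently of $T$. A tilde denotes the Mellin transform, and $e(x)=e^{2\pi ix}$.

We use the standard bounds (see [10], [11], [9], [6])
$$\sum_{\kappa_j\le T}\alpha_j\ll T^2,\qquad \kappa_j^{-\varepsilon}\ll\alpha_j\ll\kappa_j^\varepsilon,\qquad\sum_{n\le x}t_j^2(n)\ll\kappa_j^\varepsilon x,\tag{2.1}$$
$$\sum_{\kappa_j\le T}\alpha_j\Big|\sum_{n\le N}a_nt_j(n)\Big|^2\ll(T^2+N^{1+\varepsilon})\sum_{n\le N}|a_n|^2.\tag{2.2}$$
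The Rankin–Selberg bound and the Hecke relations for $F$ (see [7]) give
$$\sum_{m\le x}\sum_{n\le y}|A(m,n)|^2\ll(xy)^{1+\varepsilon}.\tag{2.3}$$

**Lemma 1.** (The Bruggeman–Kuznetsov formulas.) *Let $w$ be a weight, $|u|\le T^{2/5}$, $h(r)=w(|r|/T)|r|^{2iu}$, $\tau_r(n)=\sum_{ab=n}(a/b)^{ir}$, and*
$$I(m,n)=\frac2\pi\int_0^\infty\frac{\tau_r(m)\tau_r(n)}{|\zeta(1+2ir)|^2}h(r)\,dr.$$
*Apart from negligible errors we have, for $m,n\le T^{7/5}$,*
$$\sum_j\alpha_jt_j(m)t_j(n)h(\kappa_j)+I(m,n)=\delta_{m,n}\frac2{\pi^2}\int_0^\infty rh(r)\,dr,\tag{2.4}$$
*and for $m,n\le T^4$, with $w_u$ a weight uniformly in $u$,*
$$\sum_j\varepsilon_j\alpha_jt_j(m)t_j(n)h(\kappa_j)+I(m,n)=T\sum_c\frac{S(m,-n;c)}c\Big(\frac{mn}{c^2}\Big)^{iu}w_u\Big(\frac{\sqrt{mn}}{cT}\Big).\tag{2.5}$$

**Proof.** Convolve $h$ with a fixed even function whose Fourier transform is smooth, has compact support and equals $1$ near $0$. The result is entire, and differs from $h$ on $\mathbb R$ by $O(T^{-B}(1+|r|)^{-B})$. Apply to it the two trace formulas of [21, Chapter 2]. A contour shift bounds the Bessel transforms by $T^{O(1)}x^{3/4}$. Hence, by Weil's bound, moduli exceeding a large power of $T$ may be discarded, and for the others we may return to $h$.

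Put $g(r)=r\tanh(\pi r)h(r)$ and $G(\xi)=\int g(r)e^{2ir\xi}dr$. The two transforms are constant multiples of
$$\int\cos(x\cosh\xi)G(\xi)\,d\xi,\qquad\int\cos(x\sinh\xi)G(\xi)\,d\xi\qquad(x=4\pi\sqrt{mn}/c).$$
We may restrict smoothly to $|\xi|\le T^{-1/2}$. In the first integral $x\ll T^{7/5}$, so the phase $2r\xi\pm x\cosh\xi$ has derivative of size $T$. Integration by parts shows that the integral is negligible. The same holds for the second integral if $x/T$ exceeds a large constant.

If $x\ll T$, we expand $\exp(\pm ix(\sinh\xi-\xi))$ in powers of $\xi$ and use Fourier inversion. Up to an error $O(T^{-B})$ this gives a finite linear combination of terms $x^ag^{(k)}(x/2)$ with $k\ge3a$. Each of these is $Tx^{2iu}$ times a weight in $x/T$. ∎

Fix a smooth real function $V_0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $V_1(x)=V_0(x)-V_0(2x)$, $\mathcal H_j=H_j(\frac12,F)$, and
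$$M_j(N)=\sum_{m,n}\frac{A(m,n)t_j(n)}{m\sqrt n}V_1\Big(\frac{m^2n}N\Big).$$

**Lemma 2.** *Let $N$ run over the numbers $2^{-k}T^{10/3}\ge T^2$, $k\ge0$. For $\kappa_j\asymp T$ we have*
$$\mathcal H_j=\sum_NM_j(N)+E_j=\varepsilon_j\sum_N\overline{M_j(N)}+E_j',\qquad\sum_{\kappa_j\asymp T}\alpha_j(|E_j|^2+|E_j'|^2)\preceq T^{8/3}.$$

**Proof.** By Mellin inversion,
$$\mathcal H_j=\sum_{m,n}\frac{A(m,n)t_j(n)}{m\sqrt n}V_0\Big(\frac{m^2n}{T^{10/3}}\Big)-\frac1{2\pi i}\int_{(-1)}\widetilde V_0(s)T^{10s/3}H_j(\tfrac12+s,F)\,ds.$$
Insert (1.1) and expand the Dirichlet series. For $\Re s=-\sigma<0$ and $|s|\le T^{1/2}$ the gamma factor is $O(T^{6\sigma})$, and the rest of the line is negligible. Taking $\sigma$ large removes the terms with $m^2n>T^{8/3+\eta}$. For the other terms we take $\sigma=\eta$ and apply Minkowski's inequality in $m$ and $s$, followed by (2.2) and (2.3). The terms of the first sum with $m^2n\ll T^2$ are bounded in the same way.

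This proves the first formula. The second follows from it and (1.2), since (1.1) and Stirling's formula give $\mathcal H_j=\varepsilon_j(1+O(1/T))\overline{\mathcal H_j}$. ∎

For a positive integer $q$ we write $q=q_1q_2$, where $q_1$ is the product of the primes dividing $q$ exactly once. We let $\operatorname{rad}q$ be the product of all primes dividing $q$.

**Lemma 3.** *Let $\chi$ be a character modulo $q$, and for $q\mid D$ put $S_\chi(D)=\sum^*_{x\bmod D}\chi(x)e((x+\bar x)/D)$. For $Z\ll T^{20}$ we have*
$$\sum_{D\le Z,\ q\mid D}\frac{|S_\chi(D)|}D\preceq\frac{Z^{1/2}}q+\frac1{q_1^{1/2}\operatorname{rad}q_2}.$$

**Proof.** The sum $S_\chi(D)$ is the product over $p^k\,\|\,D$ of the sums $\sum^*_x\chi_p(x)e(u(x+\bar x)/p^k)$, where $u$ is the inverse of $D/p^k$. For $k=1$ we have Weil's bound $2\sqrt p$.

Let $k\ge2$ and $a=\lfloor k/2\rfloor$. Define $\lambda$ by $\chi_p(1+p^{k-a}y)=e(\lambda y/p^a)$, and put $\Delta=\lambda^2+4u^2$. Replacing $x$ by $x(1+p^{k-a}y)$ and averaging over $y$, we see that only the solutions of $ux^2+\lambda x-u\equiv0\pmod{p^a}$ contribute. This quadratic has at most two roots modulo $p$, and $O((\Delta,p^a)^{1/2})$ roots modulo $p^a$.

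If $k$ is odd and $p\nmid6\Delta$, the substitution $x=x_0(1+p^ay)$ turns the contribution of a root $x_0$ into $p^a$ times a quadratic Gauss sum modulo $p$. Its leading coefficient is $u(x_0+\bar x_0)/2$, whose square is $\Delta/4\not\equiv0$. So in every case the local sum is $\ll p^{k/2}\min\{(\Delta,p^k),p^{k/2-1}\}$. Therefore
$$|S_\chi(D)|\preceq D^{1/2}\min\{(\Lambda^2D_1^2+4,D_2),\ D_2^{1/2}/\operatorname{rad}D_2\},$$
where the integer $\Lambda$ depends only on $\chi$ and $D_2$.

Fix $D_2$. Then $q_2\mid D_2$, and $D_1=q'n$ with $q'=q/(q,D_2)$. For each $s\mid D_2$, the condition $s\mid(\Lambda q'n)^2+4$ confines $n$ to $O(s^\varepsilon)$ classes modulo $s$. We use the second bound in the minimum for the least member of each class, and the first bound for the others. The sum over $n$ is then
$$\preceq\frac{Z^{1/2}}{q'D_2}+\frac1{\sqrt{q'}\operatorname{rad}D_2}.$$
Multiply the second term by $(Z/D_2)^\eta$ and sum over all powerful multiples $D_2$ of $q_2$. The resulting Euler products give the lemma. ∎

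**Lemma 4.** *Let $1\le L,R,P\le T^{10}$. Let $b_\ell$ be supported on $\ell\asymp L$, with $\sum|b_\ell|^2\ll1$. Suppose that $\sum b_\ell e(\ell\alpha)$ is negligible whenever $\alpha$ is within $T^\eta/L$ of a fraction with denominator less than $P$. Then*
$$\sum_{d\ge1}\sum_{|r|\le R}\Big|\sum_kb_{dk}\frac{S(r,1;k)}{\sqrt k}\Big|^2\preceq R+L^2R^{-1/2}+LR^{1/2}P^{-1}.\tag{2.6}$$

**Proof.** Fix $d$ and put $X=L/d\gg1$. Insert a majorant $\varpi(r/R)$, where $\varpi\ge0$ is an even Schwartz function whose Fourier transform $\widehat\varpi$ is supported in $[-1,1]$. By Poisson summation,
$$\sum_r\varpi\Big(\frac rR\Big)S(r,1;k)S(r,1;k')=R\sum_{x,x'}\widehat\varpi\Big(\frac{RD}{kk'}\Big)e\Big(\frac{\bar x}k-\frac{\overline{x'}}{k'}\Big),\qquad D=k'x-kx'.$$
Here $(x,k)=(x',k')=1$, and the pair $(x,x')$ is taken modulo $\mathbb Z(k,k')$. If $D=0$, then $k=k'$ and $x=x'$. These terms contribute $O(R\sum_k|b_{dk}|^2)$.

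In the other terms $0<|D|\le Z$, where $Z\asymp X^2/R$. Choose $\sigma,\sigma'\in\mathrm{SL}(2,\mathbb Z)$ with lower rows $(k,x)$, $(k',x')$ and upper left entries $y,y'$. Then
$$\sigma'\sigma^{-1}=\begin{pmatrix}\bar p&*\\D&p\end{pmatrix},\qquad k'=Dy+pk,\qquad k=\bar pk'-Dy',$$
with $p\bar p\equiv1\pmod D$. Consequently
$$\frac yk-\frac{y'}{k'}=\frac1D\Big(\frac k{k'}+\frac{k'}k\Big)-\frac{p+\bar p}D.$$
Changing $y,y'$ multiplies $\sigma'\sigma^{-1}$ on either side by integral translations. Conversely, a representative of this double coset determines $y$, and hence the class of $(x,x')$. So the classes $(x,x')$ with given $D$ correspond bijectively to the reduced residues $p\bmod D$ for which $(k'-pk)/D$ is an integer prime to $k$.

Remove this coprimality condition by Möbius inversion, with a variable $g$. The conditions become $g\mid k$, $g\mid k'$ and $k'/g\equiv pk/g\pmod D$. The function
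$$X(kk')^{-1/2}\,\widehat\varpi(RD/kk')\,e\big((k/k'+k'/k)/D\big)$$
has bounded derivatives in $k/X$ and $k'/X$, uniformly in $D$. We separate these variables by Fourier inversion and detect the congruence by additive characters. With
$$B_\xi(\alpha)=\sum_kb_{dgk}\,e(k\alpha+\xi gk/X),$$
we are led, for $|\xi|,|\xi'|\le T^\eta$, to the sums
$$\frac RX\sum_{D\le Z}\frac1D\bigg|\sum_{q\mid D}\ \sideset{}{^*}\sum_{p\bmod D}e\Big(\pm\frac{p+\bar p}D\Big)\sideset{}{^*}\sum_{a\bmod q}B_\xi\Big(\frac{ap}q\Big)\overline{B_{\xi'}\Big(\frac aq\Big)}\bigg|.$$
Expand $a\mapsto B_\xi(a/q)$ in characters modulo $q$. By Parseval's identity and Lemma 3, the last expression is
$$\preceq\frac RX\max_{|\xi|\le T^\eta}\sum_{q\le Z}\Big(\frac{Z^{1/2}}q+\frac1{q_1^{1/2}\operatorname{rad}q_2}\Big)\sideset{}{^*}\sum_{a\bmod q}|B_\xi(a/q)|^2.\tag{2.7}$$

Put $\mathcal B=\sum_k|b_{dgk}|^2$. Detecting $dg\mid\ell$ by additive characters, we see from the hypothesis that the terms with $dgq<P$ are negligible. For the other terms in a range $q\asymp Q$, the classical large sieve bounds the first part of (2.7) by
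$$\frac RX\cdot\frac{Z^{1/2}}Q\Big(Q^2+\frac L{dg}\Big)\mathcal B\ll(L^2R^{-1/2}+LR^{1/2}P^{-1})\mathcal B.$$
In the second part fix $q_2$ and let $q_1\asymp Q$. The fractions are then spaced by $\gg1/(Q^2q_2)$, and they contribute
$$\ll\frac RX\cdot\frac{Q^2q_2+X}{Q^{1/2}\operatorname{rad}q_2}\,\mathcal B\ll\frac{L^2R^{-1/2}+R}{\operatorname{rad}q_2}\,\mathcal B.$$
Since $\sum_{n\le Z}1/\operatorname{rad}n\preceq1$ and $\sum_{d,g}\mathcal B\preceq1$, we obtain (2.6). ∎

For weights $V,W$ and $\ell\in\mathbb Z$ we now define
$$\mathcal K(\ell,t)=\sum_{m,n,c\ge1}\frac{A(m,n)}{m\sqrt n}\,\frac{S(n,\ell;c)}c\Big(\frac n{c^2}\Big)^{it}V\Big(\frac{m^2n}N\Big)W\Big(\frac{mc}C\Big).$$

**Lemma 5.** *Let $1\ll N,C,L,Z\le T^{10}$, $|t|\le Z$ and $N_\nu=T^\eta(CZ)^3/(N\nu^2)$. Apart from a negligible error, $\mathcal K(\ell,t)$ equals*
$$\sum_\pm\int_{|\tau|\le T^\eta}\lambda_\pm(t,\tau)\sum_{\substack{\nu k=\ell\\ \nu\ge1}}\sum_{n\le N_\nu}\frac{A(n,\nu)\,n^{i(\tau-t)}}{\sqrt{\nu n}\ \nu^{i(t+\tau)}}\sum_{(c,k)=1}\frac{W(\nu c/C)}{c^{1/2-i(t-3\tau)}}\,e\Big(\mp\frac{n\bar k}c\Big)d\tau,\tag{2.8}$$
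*where $\lambda_\pm\ll1$. Moreover,*
$$\sum_{|\ell|\le L}|\mathcal K(\ell,t)|^2\preceq(C+L)\big(C+(CZ)^3/N\big),\tag{2.9}$$
$$\int_{-Z}^Z\sum_{|\ell|\le L}|\mathcal K(\ell,t)|^2dt\preceq(C+L)\big(CZ+(CZ)^3/N\big).\tag{2.10}$$

**Proof.** The Voronoi formula [20, Theorem 1.18] states that, for $(d,c)=1$ and $\phi\in C_c^\infty(0,\infty)$,
$$\sum_nA(m,n)e\Big(\frac{n\bar d}c\Big)\phi(n)=c\sum_\pm\sum_{\nu\mid mc}\sum_n\frac{A(n,\nu)}{\nu n}S\Big(md,\pm n;\frac{mc}\nu\Big)\phi_\pm\Big(\frac{\nu^2n}{c^3m}\Big),$$
where $\phi_\pm(x)=\int_{(\sigma)}\widetilde\phi(s)\gamma_\pm(s)x^s\,ds$. The factors $\gamma_\pm$ depend only on $F$. They are holomorphic for $\sigma=\Re s\le\frac12$ and are $O_\sigma((1+|s|)^{3/2-3\sigma})$ there.

Open the Kloosterman sum in $\mathcal K$, apply this formula, and put $q=mc$. We obtain
$$\sum_\pm\sum_q\frac{W(q/C)}{q^{3/2-it}}\sum_{\nu\mid q}\sum_n\frac{A(n,\nu)}{\sqrt n\,(\nu^2n)^{it}}V_\pm\Big(\frac{\nu^2nN}{q^3}\Big)\sideset{}{^*}\sum_{x\bmod q/\nu}e\Big(\frac{\pm n\bar x}{q/\nu}\Big)\sum_{c\mid q}\ \sideset{}{^*}\sum_{d\bmod c}e\Big(\frac{d(\ell+\nu x)}c\Big),$$
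with $V_\pm(y)=\int_{(0)}\widetilde V(s)\gamma_\pm(\frac12-it+s)y^sds$. The last double sum is $q$ if $q\mid\ell+\nu x$, and is zero otherwise. This forces $\ell=\nu k$, $(k,q/\nu)=1$ and $x\equiv-k$. Moving the line to the left removes the terms with $n>N_\nu$. Writing $c$ for $q/\nu$, we get (2.8).

For fixed $\tau$ and $\nu$, apply Cauchy's inequality to the sum over $c\asymp C/\nu$. Each class modulo $c$ contains $O(1+L/C)$ values of $k$. Orthogonality and the mean value theorem for Dirichlet polynomials give
$$\sum_{a\bmod c}\int_{-Z}^Z\Big|\sum_{n\le N_\nu}a_nn^{-it}e(an/c)\Big|^2dt\ll(cZ+N_\nu)\sum|a_n|^2.$$
Without the integral, the factor on the right is $c+N_\nu$. Minkowski's inequality in $\nu$ and (2.3) now give (2.10) and (2.9). ∎

**Lemma 6.** *Let $T^2\le N\le T^{10/3}$, $T^{2/3}\le L\ll T^2$, and*
$$U=TL^{-1/2},\qquad C=N^{1/2}U^{-1},\qquad P=\max(1,T^{2/3-22\eta}U^{-2}).\tag{2.11}$$
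*Let $\mathfrak m$ be the set of $x\bmod1$ at distance greater than $T^{9\eta}U/L$ from every fraction with denominator less than $P$. For every weight $w$ and $|t|\le UT^{2\eta}$,*
$$\int_{\mathfrak m}\Big|\sum_\ell w(|\ell|/L)\mathcal K(\ell,t)e(\ell x)\Big|^2dx\preceq T^{8/3}U^{-1}.$$

**Proof.** We treat $\ell>0$; negative $\ell$ only interchanges the signs in (2.8). By duality we must bound $|\sum b_\ell\mathcal K(\ell,t)|^2$, where
$$b_\ell=w(\ell/L)\int_{\mathfrak m}p(x)e(\ell x)\,dx,\qquad\|p\|_2=1.$$
If $t'\ll UT^{8\eta}$, Poisson summation shows that $\sum w(\ell/L)\ell^{it'}e(\ell y)$ is negligible when the distance from $y$ to $\mathbb Z$ is $\gg T^{9\eta}U/L$. Hence $b_\ell\ell^{it'}$ satisfies the hypothesis of Lemma 4.

Use (2.8) with $Z=UT^{2\eta}$, so that $N_\nu=T^{7\eta}N^{1/2}\nu^{-2}$, and write
$$e(\mp n\bar k/c)=e(\pm n\bar c/k)\,e(\mp n/(ck)).$$
Here $T^{-10}\le n/(ck)\ll T^{7\eta}U/L\le T^{7\eta}$. Mellin inversion therefore replaces the last factor by $(n/ck)^{i\tau'}$ with $|\tau'|\le T^{8\eta}$, at a cost $\preceq1$. We are left with
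$$\sum_{\nu,k}b_{\nu k}k^{it_1}\sum_{n\le N_\nu}a_{\nu,n}\sum_{(c,k)=1}c^{-1/2+it_2}W(\nu c/C)\,e(\pm n\bar c/k),$$
where $t_1,t_2\ll UT^{8\eta}$ and $\sum|a_{\nu,n}|^2\preceq1$. By Poisson summation, the sum over $c$ is
$$\frac1k\sum_{h\in\mathbb Z}S(h,\pm n;k)\int_0^\infty x^{-1/2+it_2}W(\nu x/C)e(-hx/k)\,dx.$$

For $h=0$ we use $|S(0,n;k)|\le(n,k)$. By Cauchy's inequality the square of this contribution is
$$\preceq\sum_\nu\sum_{k\asymp L/\nu}\frac{CN_\nu}{\nu k^2}\sum_n|a_{\nu,n}|^2(n,k)\preceq\frac N{UL}\le\frac{T^{8/3}}U.$$

For $h\ne0$ the integral equals
$$\frac1{2\pi i}\int_{(0)}\widetilde W(s)\Big(\frac C\nu\Big)^s\Gamma(\tfrac12+it_2-s)\Big(\frac{2\pi ih}k\Big)^{s-1/2-it_2}ds.$$
Moving the line to the left removes the terms with $|h|>T^{9\eta}LU/C$, so that $|h|n\le T^{2+16\eta}$ in the rest. On the line $\Re s=0$ the variables are separated and the integrand is $O(|\widetilde W(s)|(k/|h|)^{1/2})$. We may assume $|s|\le T^\eta$.

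Now insert Selberg's identity $S(h,n;k)=\sum_{g\mid(h,n,k)}g\,S(hn/g^2,1;k/g)$. This gives sums
$$\sum_{\nu,g}\ \sum_{|r|\le T^{2+16\eta}}c_{\nu,g}(r)\sum_kb_{\nu gk}(\nu gk)^{it'}\frac{S(r,1;k)}{\sqrt k},\qquad|c_{\nu,g}(r)|\le\sum_{hn=|r|}h^{-1/2}|a_{\nu,gn}|,$$
with $t'\ll UT^{8\eta}$. The divisor bound shows that $\sum_{\nu,g,r}|c_{\nu,g}(r)|^2\preceq1$.

Apply Cauchy's inequality, lengthen the sum over $r$ to $|r|\le R=T^{2+16\eta}+L^{4/3}$, and use Lemma 4. The square of our sum is
$$\preceq T^2+L^{4/3}+LT/P+L^{5/3}/P.$$
Recall that $L=T^2U^{-2}$ and $1\ll U\le T^{2/3}$. We have $1/P\preceq U^2T^{-2/3}$, and also $1/P\le P^{-1/2}\preceq UT^{-1/3}$. Each of the four terms is therefore $\preceq T^{8/3}/U$. ∎

**Lemma 7.** *Let $v_k$ be finitely many vectors in a Hilbert space, $\xi_k\asymp X$, and $1\ll Z\le T^{10}$. Then*
$$X\int_{|\theta|\le Z/X}\Big\|\sum v_ke(\theta\xi_k)\Big\|^2d\theta\ll_B\int_{|t|\le ZT^\eta}\Big\|\sum v_k\xi_k^{it}\Big\|^2dt+T^{-B}\Big(\sum\|v_k\|\Big)^2.$$

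**Proof.** We may take $X=1$. With a weight $w$ equal to $1$ at the $\xi_k$, write $w(\xi)e(\theta\xi)=\int K(\theta,t)\xi^{it}dt$. By Plancherel's theorem for the Mellin and Fourier transforms, the kernel $K$ defines a bounded operator on $L^2$. For $|\theta|\le Z$ and $|t|>ZT^\eta$, integration by parts gives $K\ll_B|t|^{-B}$. ∎

Let $G=\mathrm{PSL}(2,\mathbb R)$ and
$$\mathsf n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad\mathsf a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad\bar{\mathsf n}(z)=\begin{pmatrix}1&0\\z&1\end{pmatrix}.$$
In the coordinates $\mathsf n(x)\mathsf a(y)\bar{\mathsf n}(z)$, Haar measure is $y^{-2}dx\,dy\,dz$. The following facts are standard; see [3] and [1].

**Lemma 8.** (The Kirillov model.) *The $\psi_j$ generate mutually orthogonal invariant subspaces of $L^2(\Gamma\backslash G)$. There is a linear map $\varphi\mapsto\psi_{j,\varphi}$ from $L^2(\mathbb R^\times,dv/|v|)$ onto the $j$-th of these, which is an isometry up to an absolute constant factor. Functions in $C_c^\infty(\mathbb R^\times)$ give smooth vectors, and for smooth vectors*
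$$\psi_{j,\varphi}(\mathsf n(x)\mathsf a(y))=\sqrt{\alpha_j}\sum_{n\ne0}t_j(|n|)|n|^{-1/2}\varphi(ny)e(nx).$$
*Right translation by $\bar{\mathsf n}(z)$ is generated by the operator $\frac i{2\pi}(v\,\partial_v^2+\lambda_j/v)$.*

## 3. The proof of Theorem 1

We consider sequences $\beta=(\beta_j)$ supported on $\kappa_j\asymp T$, and put
$$\|\beta\|^2=\sum_j\alpha_j|\beta_j|^2,\qquad\widehat\beta(\ell,u)=\sum_j\alpha_j\beta_jt_j(\ell)\kappa_j^{2iu}.$$
For $k=1,2$ let $\mathcal R_k$ be the set of $(\ell,u)\in\mathbb N\times\mathbb R$ with
$$|u|\le T^{1/3+2k\eta},\qquad\ell(1+u^2)\le T^{4/3+3k\eta}.$$
Put $\mathcal E_k(\beta)=T^{-1}\|\widehat\beta\|_{L^2(\mathcal R_k)}$, with counting measure in $\ell$. The main step is to show that, for $T^2\le N\le T^{10/3}$,
$$\sum_j\alpha_jM_j(N)\overline{\beta_j}\preceq T^{4/3}\|\beta\|+T^{5/3}\mathcal E_1(\beta).\tag{3.1}$$
The last term comes from a neighbourhood of the cusp. It will be removed afterwards by means of the functional equation.

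*The Poincaré series.* Let $\varphi(v)=\varphi_0(v/T^2)$, where $\varphi_0$ is a real weight equal to $1$ on $[\frac12,4]$. Put
$$\Phi=\sum_j\sqrt{\alpha_j}\,\beta_j\psi_{j,\varphi},\qquad\text{so that }\|\Phi\|\ll\|\beta\|.$$
Let $\varphi_{j,z}$ be the Kirillov function of the translate of $\psi_{j,\varphi}$ by $\bar{\mathsf n}(z)$. Then
$$\varphi_{j,z}(v)=\varphi(v)e\Big(\frac{z\lambda_j}{4\pi^2v}\Big)+r_{j,z}(v),\qquad\|r_{j,z}\|\ll(1+|z|)^3T^{-2}.\tag{3.2}$$
Indeed, applying $v\,\partial_v^2$ to the first term gives a function of norm $O((1+z^2)T^{-2})$. So (3.2) follows from Lemma 8, Duhamel's formula and unitarity.

Fix a real even Schwartz function $\omega_0$ whose Fourier transform is supported on $|\xi|\asymp1$ and equals $1$ at all the points $\lambda_j/(4\pi^2v)$ which occur in the first term of (3.2). Put $\omega(z)=\omega_0(z)V_0(2|z|T^{-\eta})$. Let $W_0$ be a weight supported in $[1,2]$ with $\int W_0(y)\,dy/y=1$. Define
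$$f(\mathsf n(x)\mathsf a(y)\bar{\mathsf n}(z))=\omega(z)\,y\sum_{m,n}\frac{A(m,n)}mV_1\Big(\frac{m^2n}N\Big)W_0\Big(\frac{Ny}{m^2T^2}\Big)e(nx),$$
$$\Psi(g)=\sum_{\sigma\in\Gamma_\infty\backslash\Gamma}f(\sigma g)=f(g)+\Psi^*(g).$$
Unfolding, and using (3.2), (2.1) and (2.3), we find
$$\langle\Psi,\psi_{j,\varphi}\rangle-\sqrt{\alpha_j}\,M_j(N)\preceq N^{1/2}T^{-2}.$$
Hence the left side of (3.1) differs from $\langle\Psi,\Phi\rangle$ by $\preceq T^{2/3}\|\beta\|$.

Minkowski's inequality in $m$ and (2.3) give $\|f\|\preceq T$. On the support of $f$ we have $\Im(gi)\gg T^{2-2\eta}/N$, so that $\Psi(g)$ has $O(NT^{2\eta-2})$ non-zero terms [11, Lemma 2.10]. Therefore
$$\|\Psi\|\preceq N^{1/2}\le T^{5/3}.\tag{3.3}$$

*The neighbourhood of the cusp.* Let $\mathcal C$ be the image in $\Gamma\backslash G$ of the points $\mathsf n(x)\mathsf a(y)\bar{\mathsf n}(z)$ with
$$|z|\le T^{1/3},\qquad y\ge Y_z:=T^{2/3}(1+z^2).$$
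By Lemma 8 and Parseval's identity,
$$\int_{\mathcal C}|\Phi|^2\le\int_{|z|\le T^{1/3}}\int_{\mathbb R}\ \sum_{1\le\ell\le|v|/Y_z}\Big|\sum_j\alpha_j\beta_jt_j(\ell)\varphi_{j,z}(v)\Big|^2\frac{dv}{v^2}\,dz.$$
By Cauchy's inequality and (2.1), the remainder in (3.2) contributes
$$\preceq\|\beta\|^2\int_{|z|\le T^{1/3}}T^2Y_z^{-1}(1+|z|)^6T^{-4}\,dz\ll T^{-1}\|\beta\|^2.$$
In the main term $v\asymp T^2$. We split $1+|z|$ dyadically and apply Lemma 7 with $\xi_j=\kappa_j^2/(4\pi^2v)$. This gives
$$\int_{\mathcal C}|\Phi|^2\preceq\mathcal E_1(\beta)^2+T^{-1}\|\beta\|^2.$$
In view of (3.3), the inequality (3.1) will follow from
$$\int_{(\Gamma\backslash G)\setminus\mathcal C}|\Psi|^2\preceq T^{8/3}.\tag{3.4}$$

*The proof of (3.4).* We pass to the coordinates
$$g=\mathsf n(x)\begin{pmatrix}0&-1/\gamma\\ \gamma&\delta\end{pmatrix},\qquad\gamma>0,\qquad\theta=\gamma\delta,\qquad dg=2\,dx\,d\theta\,\frac{d\gamma}\gamma.$$
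Reducing the point $g\,\mathsf a(T^{-2})i$ to the standard fundamental domain, we see that the set $\gamma\le2T$, $|\delta|\le2/T$, $x\bmod1$ covers $\Gamma\backslash G$ up to measure zero. Let $\Omega$ be the part of this set which does not lie over $\mathcal C$. As $\|f\|\preceq T$, it suffices to bound $\int_\Omega|\Psi^*|^2$.

In the earlier coordinates $y=\delta^{-2}$ and $z=\gamma/\delta$. Hence $|\delta|<T^{-1/3}\gamma$ on $\Omega$. Let $\Omega_L$ be the part of $\Omega$ where $L\le\gamma^2\le2L$, and define $U,C,P$ by (2.11). On $\Omega_L$ we have $\theta\ll1/U$.

Let $\sigma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $c>0$, and put $u=x+d/c$. Matrix multiplication gives $\sigma g=\mathsf n(x')\mathsf a(y')\bar{\mathsf n}(z)$, where
$$x'=\frac ac+\frac{\theta\rho}{c^2},\qquad y'=\frac{\gamma^2\rho^2}{c^2},\qquad z=-\gamma^2u\rho,\qquad\rho=\frac1{1-\theta u}=1-\frac{\delta z}\gamma.\tag{3.5}$$
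If $c<P$ and $|u|\le T^{10\eta}U/L$, then $\rho\asymp1$, $z\ll T^{10\eta}U\le T^{1/3-\eta}$ and $y'\gg T^{2/3+44\eta}U^2$. In that case $g$ lies over $\mathcal C$. Thus on $\Omega_L$,
$$|x+d/c|>T^{10\eta}U/L\qquad\text{whenever }c<P.\tag{3.6}$$

Unfold the sum over $d$ and change the variable from $u$ to $z$. Since $y'|du|=c^{-2}|dz|$, we obtain
$$\int_0^1\Psi^*(g)e(-\ell x)\,dx=\int\omega(z)\,e\Big(\frac{\ell z}{\gamma^2\rho}\Big)\mathcal J(\ell;\gamma\rho,\theta\rho)\,dz,\tag{3.7}$$
where
$$\mathcal J(\ell;\gamma,\theta)=\sum_{m,n,c}\frac{A(m,n)}{mc^2}S(n,\ell;c)\,e\Big(\frac{n\theta}{c^2}\Big)V_1\Big(\frac{m^2n}N\Big)W_0\Big(\frac{\gamma^2N}{(mcT)^2}\Big).$$
Here $\rho=1+O(T^{\eta-1/3})$, $mc\asymp C$ and $n/c^2\asymp U^2$. In particular $C\gg1$, so only $O(\log T)$ dyadic values of $L$ occur.

The total phase in (3.7) has $z$-derivative $\ell/(\gamma\rho)^2+O(1/L)$. Integration by parts therefore removes the terms with $|\ell|>(L+1)T^\eta$.

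If $L\ge T^{2/3}$ we can say more. In the remaining terms the integrand is $\omega(z)e(\ell z/\gamma^2)$ times a function whose $k$-th derivative is $O(T^{-k/2})$, apart from factors independent of $z$. By Taylor's formula and the choice of $\omega_0$, only $|\ell|\asymp L$ contributes.

Accordingly we insert a cut-off $\chi(\ell)$. For $L<T^{2/3}$ it is the indicator function of $|\ell|\le(L+1)T^\eta$. Otherwise it is $w(|\ell|/L)$ for a suitable weight $w$.

Now sum the Fourier series and apply Minkowski's inequality in $z$. For fixed $z$, the map
$$(x,\gamma,\theta)\mapsto\big(x+z/(\gamma^2\rho),\ \gamma\rho,\ \theta\rho\big)$$
is $g\mapsto g\,\bar{\mathsf n}(-z)$, so it preserves measure. By (3.6) it sends $x$ into the set $\mathfrak m$ of Lemma 6, which is the whole circle if $P=1$. Hence
$$\int_{\Omega_L}|\Psi^*|^2\ll1+\sup_{\gamma^2\asymp L}\int_{\theta\ll1/U}\int_{\mathfrak m}\Big|\sum_\ell\chi(\ell)\mathcal J(\ell;\gamma,\theta)e(\ell x)\Big|^2dx\,d\theta.$$
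Apply Lemma 7 to the numbers $n/c^2\asymp U^2$, and note that $\sqrt n/c=U(m^2n/N)^{1/2}C/(mc)$. For suitable weights $V,W$ we get
$$\int_{\Omega_L}|\Psi^*|^2\ll1+\int_{|t|\le UT^{2\eta}}\int_{\mathfrak m}\Big|\sum_\ell\chi(\ell)\mathcal K(\ell,t)e(\ell x)\Big|^2dx\,dt.$$
If $L\ge T^{2/3}$, this is $\preceq T^{8/3}$ by Lemma 6. If $L<T^{2/3}$, then $U>T^{2/3}$, and (2.10) gives the bound
$$\preceq N/U+(L+1)N^{1/2}\ll T^{8/3}.$$
This proves (3.4), and with it (3.1).

*The removal of the last term in (3.1).* Let $w_1$ be a real weight with $w_1(\kappa_j/T)=1$ on the support of $\beta$. For $x\in L^2(\mathcal R_2)$ put
$$h_\ell(r)=\frac\pi{2r^2}w_1\Big(\frac rT\Big)\int x(\ell,u)r^{-2iu}du,\qquad x^\flat_j=\sum_\ell t_j(\ell)h_\ell(\kappa_j).$$
By (2.4), the positivity of the continuous part, and Plancherel's theorem, $\|x^\flat\|\ll T^{-1}\|x\|$. By duality,
$$\mathcal E_2(\beta)\ll\|\beta\|.\tag{3.8}$$

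Take for $x$ the restriction of $\widehat\beta$ to $\mathcal R_2$, and write $\beta^\flat=x^\flat$. We claim that
$$\|\beta^\flat\|\ll\mathcal E_2(\beta),\qquad\mathcal E_1(\beta-\beta^\flat)\preceq T^{-1/3}\mathcal E_2(\beta)+T^{-10}\|\beta\|.\tag{3.9}$$
The first bound has just been shown. For the second, evaluate $\widehat{\beta^\flat}(\ell,u)$ on $\mathcal R_1$ by (2.4). The diagonal term is
$$\frac1\pi\int x(\ell,u')\int_0^\infty w_1(r/T)r^{2i(u-u')}\frac{dr}r\,du'.$$
The inner integral decays rapidly in $|u-u'|$, and $(\ell,u')\in\mathcal R_2$ when $|u-u'|\le T^\eta$. So we may replace $x$ by $\widehat\beta$. By Mellin inversion the diagonal term is then $\widehat\beta(\ell,u)$.

The continuous part is $\mathcal S^*\mathcal M\mathcal Sx$, where $\mathcal M$ is multiplication by a function of size $\preceq T^{-2}$, and
$$\mathcal Sx(r)=\sum_\ell\tau_r(\ell)\int x(\ell,u)r^{-2iu}du\qquad(r\asymp T).$$
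To bound $\mathcal S$, note that the numbers $\log(a/b)$ with $(a,b)=1$ and $ab\le Y$ are spaced by $\gg1/Y$. Writing $\ell=d^2ab$, the mean value theorem and Cauchy's inequality in $d$ give, for $L\le T^2$,
$$\int_{r\asymp T}\Big|\sum_{\ell\le L}a_\ell\tau_r(\ell)\Big|^2dr\preceq(TL^{1/2}+L)\sum|a_\ell|^2.$$
For $L=T^{4/3+6\eta}/(1+u^2)$, the factor on the right is $\preceq T^{5/3}/(1+|u|)$. Cauchy's inequality in $u$ yields $\|\mathcal S\|^2\preceq T^{5/3}$, which proves (3.9).

Next we show that, for every weight $w$,
$$\mathcal E_2\big((w(\kappa_j/T)\mathcal H_j)_j\big)\preceq T^{4/3}.\tag{3.10}$$
We use the second formula of Lemma 2. The terms $E_j'$ are admissible by (3.8). To the terms $\varepsilon_j\overline{M_j(N)}$ we apply (2.5).

In the continuous part we have
$$\sum_{m,n}\overline{A(m,n)}\,\tau_r(n)(m^2n)^{-s}=L(s+ir,\overline F)L(s-ir,\overline F).$$
The classical bound $\int_{-T}^T|L(\frac12+ir,\overline F)|^2dr\preceq T^{3/2}$ shows that this part is $\preceq T^{3/2}$ for each $(\ell,u)$. Since $\mathcal R_2$ has measure $\preceq T^{4/3}$, it contributes $\preceq T^{7/3}$ to $\mathcal E_2^2$.

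In the Kloosterman part let $\ell\asymp L$, so that $mc\asymp C:=(NL)^{1/2}/T\le T^{2/3}L^{1/2}$. By Mellin inversion of $w_u$, this part is
$$\ll T\int_{|\tau|\le T^\eta}|\mathcal K(-\ell,u+\tau)|\,d\tau+1,$$
where $\mathcal K$ is formed with $\overline F$. Put $Z=|u|+T^\eta$. On $\mathcal R_2$ we have $C^2Z^3/N=LZ^3/T^2\le1$ and $L\preceq T^{2/3}L^{1/2}$. Thus (2.9) gives
$$\sum_{\ell\asymp L}|\mathcal K(-\ell,u+\tau)|^2\preceq T^{4/3}L\preceq\frac{T^{8/3}}{1+u^2}.$$
Integration over $u$ proves (3.10).

Finally, let $0\le w\le1$ be a weight equal to $1$ on $[1,2]$. Put
$$\beta_j=w(\kappa_j/T)\mathcal H_j,\qquad\mathfrak S=\sum_j\alpha_jw(\kappa_j/T)|\mathcal H_j|^2\ge\|\beta\|^2.$$
Then
$$\mathfrak S=\sum_j\alpha_j\mathcal H_j\overline{\beta_j^\flat}+\sum_j\alpha_j\mathcal H_j\overline{(\beta_j-\beta_j^\flat)}.$$
In the first sum insert the definition of $\beta^\flat$. Cauchy's inequality and (3.10), used with the weights $w(v)$ and $v^{-2}w_1(v)$, bound it by $\preceq T^{8/3}$. By Lemma 2, (3.1), (3.9) and (3.10), the second sum is
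$$\preceq T^{4/3}(\mathfrak S^{1/2}+T^{4/3})+T^{5/3}\cdot T^{-1/3}\cdot T^{4/3}.$$
Hence $\mathfrak S\preceq T^{8/3}$. As $\eta$ is arbitrarily small, summation over dyadic ranges gives (1.3). ∎

## 4. The proof of Theorem 2

X. Li [17] proved that
$$\sum_j\alpha_je^{-\kappa_j^2/K^2}H_j(\tfrac12,F)H_j(\tfrac12)\sim c_FK^2\qquad(K\to\infty),\tag{4.1}$$
where $c_F$ is a positive multiple of $L(1,F)L(1,\overline F)$, and so is not zero. Jutila [13] proved that
$$\sum_{\kappa_j\le T}\alpha_jH_j^{12}(\tfrac12)\ll T^{4+\varepsilon}.\tag{4.2}$$
Take $K=T/\log T$, so that the terms of (4.1) with $\kappa_j>T$ are negligible. Let $\mathcal N$ be the number in Theorem 2. Hölder's inequality with the exponents $2$, $12$ and $12/5$, together with (1.3), (4.2) and (2.1), gives
$$T^{2-\varepsilon}\ll T^{4/3}\,T^{1/3}\,\mathcal N^{5/12}.$$
Thus $\mathcal N\gg T^{4/5-\varepsilon}$. ∎

With (1.2) in place of (1.3), the same argument gives only the exponent $2/5$.

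## 5. The exponent in Theorem 1

The loss in Theorem 1 is already visible in Lemma 6 when $U\asymp1$. There the moduli and the arguments of the Kloosterman sums both have size $L=T^2$. With $R=L$, Lemma 4 gives $L^{3/2}$, which corresponds to (1.2). Lengthening the sum to $R=L^{4/3}$ balances the first two terms of (2.6), and the removal of the neighbourhood of the cusp brings the third down to the same size.

The expected exponent $2$ corresponds to the bound $L^{1+\varepsilon}$ in (2.6) when $R=L$. Any improvement of the term $L^2R^{-1/2}$ would seem to require cancellation among the sums $S_\chi(D)$, which Lemma 3 estimates only in absolute value.

## References

[1] V. Blomer and G. Harcos, The spectral decomposition of shifted convolution sums, Duke Math. J. **144** (2008), 321–339.

[2] V. Blomer and R. Khan, Twisted moments of $L$-functions and spectral reciprocity, Duke Math. J. **168** (2019), 1109–1177.

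[3] R.W. Bruggeman and Y. Motohashi, A new approach to the spectral theory of the fourth moment of the Riemann zeta-function, J. reine angew. Math. **579** (2005), 75–114.

[4] J.B. Conrey and H. Iwaniec, The cubic moment of central values of automorphic $L$-functions, Ann. of Math. **151** (2000), 1175–1216.

[5] A. Dasgupta, W.H. Leung and M.P. Young, The second moment of the $GL_3$ standard $L$-function on the critical line, arXiv:2407.06962.

[6] J.-M. Deshouillers and H. Iwaniec, Kloosterman sums and Fourier coefficients of cusp forms, Invent. Math. **70** (1982), 219–288.

[7] D. Goldfeld, Automorphic forms and $L$-functions for the group $\mathrm{GL}(n,\mathbb R)$, Cambridge University Press, 2006.

[8] D.R. Heath-Brown, A mean value estimate for real character sums, Acta Arith. **72** (1995), 235–275.

[9] J. Hoffstein and P. Lockhart, Coefficients of Maass forms and the Siegel zero, Ann. of Math. **140** (1994), 161–181.

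[10] A. Ivić and M. Jutila, On the moments of Hecke series at central points II, Funct. Approx. Comment. Math. **31** (2003).

[11] H. Iwaniec, Spectral methods of automorphic forms (2nd ed.), Amer. Math. Soc., Providence, 2002.

[12] H. Jacquet, I.I. Piatetski-Shapiro and J.A. Shalika, Rankin–Selberg convolutions, Amer. J. Math. **105** (1983), 367–464.

[13] M. Jutila, The twelfth moment of central values of Hecke series, J. Number Theory **108** (2004), 157–168.

[14] R. Khan, The fifth moment of Hecke $L$-functions in the weight aspect, arXiv:1801.02212.

[15] S. Kumar, Subconvexity bound for $\mathrm{GL}(3)\times\mathrm{GL}(2)$ $L$-functions in $\mathrm{GL}(2)$ spectral aspect, arXiv:2007.05043.

[16] C.-H. Kwan, Spectral moment formulae for $GL(3)\times GL(2)$ $L$-functions III: the twisted case, arXiv:2311.15417.

[17] X. Li, The central value of the Rankin–Selberg $L$-functions, Geom. Funct. Anal. **18** (2009), 1660–1695.

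[18] X. Li, Bounds for $GL(3)\times GL(2)$ $L$-functions and $GL(3)$ $L$-functions, Ann. of Math. **173** (2011), 301–336.

[19] Y. Lin, R. Nunes and Z. Qi, Strong subconvexity for self-dual $\mathrm{GL}(3)$ $L$-functions, Int. Math. Res. Not. (2023).

[20] S.D. Miller and W. Schmid, Automorphic distributions, $L$-functions, and Voronoi summation for $GL(3)$, Ann. of Math. **164** (2006), 423–488.

[21] Y. Motohashi, Spectral theory of the Riemann zeta-function, Cambridge University Press, 1997.

[22] M.P. Young, The second moment of $GL(3)\times GL(2)$ $L$-functions, integrated, Adv. Math. **226** (2011), 3550–3578.

[23] M.P. Young, The second moment of $GL(3)\times GL(2)$ $L$-functions at special points, Math. Ann. **356** (2013), 1005–1028.

[24] Subconvexity for $\mathrm{GL}(3)\times\mathrm{GL}(2)$ $L$-functions in the $\mathrm{GL}(2)$ spectral aspect, preprint, arXiv:2612.09870.
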